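\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\R{{\mathbb R}}
\def\L{{\bf L}}
\def\D{{\cal D}}
\def\O{{\cal O}}
\def\C{{\cal C}}
\def\ve{\varepsilon}
\def\tv{\mathop{\mathrm{Tot.Var.}}}
\def\sgn{\mathop{\mathrm{sign}}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf On the Entropy Rate Criterion for Hyperbolic Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1973 Dafermos proposed to select, among the weak solutions of a system of
conservation laws, the one whose total entropy decreases fastest. We determine
what this criterion selects for the Cauchy problem with small total variation,
for an arbitrary strictly hyperbolic $n\times n$ system in one space dimension.
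A weak solution which satisfies it at almost every time is the vanishing
viscosity solution. Conversely, the latter satisfies it at every time, among
competitors which are asymptotically self-similar at the points of jump.
A scalar example shows that, without this restriction on the competitors, no
solution need satisfy the criterion. The positive results hold with any
uniformly convex function in place of the entropy, and include an $\L^1$ error
estimate in terms of the missing dissipation.
\end{abstract}

\section{Introduction}

Let $f$ be a smooth flux, defined near the origin of $\R^n$, whose Jacobian has
real eigenvalues $\lambda_1(u)<\cdots<\lambda_n(u)$. We study the problem
\begin{equation}\label{cl}
u_t+f(u)_x~=~0,\qquad\qquad u(0,x)~=~\bar u(x).
\end{equation}
By the theorem of Bianchini and Bressan \cite{BiB}, the vanishing viscosity limits
form a semigroup $S$ on a closed domain $\D\subset\L^1(\R;\R^n)$, with
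\begin{equation}\label{lip}
\|S_t\bar u-S_s\bar v\|_{\L^1}~\le~L\bigl(|t-s|+\|\bar u-\bar v\|_{\L^1}\bigr).
\end{equation}
The domain contains every integrable function of sufficiently small variation. It
can be chosen so that $M\doteq\sup_{\bar u\in\D}\tv\{\bar u\}$ is as small as we wish.

When genuine nonlinearity fails, one entropy inequality is not enough to single
out these solutions \cite{LF}. Dafermos \cite{D73} proposed to ask for more: the
total entropy should decrease at the highest possible rate. This raised the
question whether maximal dissipation and vanishing viscosity select the same
solution. He proved that they do for piecewise smooth solutions of a scalar law and
of the equations of elasticity. For general systems with a convex entropy,
the question was studied for self-similar solutions of the Riemann problem, where
the admissible fan of weak waves minimizes the entropy production
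\cite{D89,D09}; see also \cite[Section 9.7]{Dbook}. The two criteria can disagree for
strong shocks in gas dynamics \cite{H}. They can also disagree in two space dimensions
\cite{CK}; see \cite{CFKM} for recent work in that setting. To our knowledge, the
question has remained open for the Cauchy problem (\ref{cl}) in its natural class,
that of solutions with small total variation. We answer it here.

Fix a $\C^2$ function $\eta$ with $D^2\eta(0)$ positive definite, and set
\[
H(u)~\doteq~\int_\R\eta\bigl(u(x)\bigr)\,dx .
\]
We normalize $f(0)=0$, $\eta(0)=0$, $\nabla\eta(0)=0$. In the original problem $\eta$
is an entropy, but we shall not need this. For example, $\eta(u)=|u|^2$ is allowed for
every system. The following notions will be used.

\begin{itemize}
\item[{\bf (A1)}] {\bf (Weak solutions)} {\it A weak solution is a map
$u:[t_0,t_1]\to\D$, continuous in $\L^1$, which satisfies $u_t+f(u)_x=0$ in
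distributions. No admissibility condition is imposed.}

\item[{\bf (A2)}] {\bf (Entropy rate criterion)} {\it A competitor of $u$ at time $\tau$
is a weak solution $v$, defined on some interval $[\tau,\tau+h_0]$, with $v(\tau)=u(\tau)$.
We say that $u$ satisfies the criterion at time $\tau$, in a given class, if no
competitor in this class has
\begin{equation}\label{beat}
\limsup_{h\to0+}\frac{H(v(\tau+h))-H(u(\tau))}{h}~<~
\liminf_{h\to0+}\frac{H(u(\tau+h))-H(u(\tau))}{h}\,.
\end{equation}}

\item[{\bf (A3)}] {\bf (Tangent fans)} {\it A weak solution $v$ has a tangent fan at
$(\tau,y)$ if the functions $v(\tau+rt,\,y+rx)$ converge in $\L^1_{loc}([0,\infty[\,\times\R)$
as $r\to0+$. A competitor at time $\tau$ is tangential if it has a tangent fan at
$(\tau,y)$ for every jump point $y$ of $v(\tau)$.}
\end{itemize}
The limit in {\bf (A3)} is a self-similar solution $\omega(x/t)$ of a Riemann problem.
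Piecewise smooth solutions have tangent fans at every point, and so do
the trajectories of $S$.

In the first two theorems, $M$ is small enough, depending only on $f$ and $\eta$.

\begin{theorem}\label{t:1}
For every $\bar u\in\D$ the limit
\begin{equation}\label{Rdef}
R(\bar u)~\doteq~\lim_{h\to0+}\frac{H(S_h\bar u)-H(\bar u)}{h}
\end{equation}
exists. Every weak solution $u:[0,T]\to\D$ satisfies $\frac{d}{dt}H(u(t))\ge R(u(t))$ for
a.e.\ $t$. Moreover, with a constant $C$ independent of $u$, for all $t\in[0,T]$ one has
\begin{equation}\label{main}
\bigl\|u(t)-S_tu(0)\bigr\|_{\L^1}^2~\le~C\left(\int_0^t\tv\{u(s)\}\,ds\right)
\left(H(u(t))-H(u(0))-\int_0^tR(u(s))\,ds\right).
\end{equation}
\end{theorem}

\begin{theorem}\label{t:2}
\begin{itemize}
\item[(i)] If a weak solution $u:[0,T]\to\D$ satisfies the entropy rate criterion at
a.e.\ time, in any class containing the trajectories of $S$, then $u(t)=S_tu(0)$ for all $t$.
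\item[(ii)] Let $u$ be a trajectory of $S$. At every time $\tau$, every tangential
competitor $v$ satisfies
\[
\liminf_{h\to0+}\frac{H(v(\tau+h))-H(u(\tau))}{h}~\ge~
\lim_{h\to0+}\frac{H(u(\tau+h))-H(u(\tau))}{h}\,.
\]
\end{itemize}
Hence, in the class of tangential competitors, for each $\bar u\in\D$ the criterion
selects exactly one solution of (\ref{cl}), namely $S_t\bar u$.
\end{theorem}

The restriction to tangential competitors cannot be dropped. Nor can it be replaced by
the local entropy inequality.

\begin{theorem}\label{t:3}
There is a flux $f\in\C^\infty(\R)$ with the following property. Let $\eta(u)=u^2/2$ and
$q'(u)=uf'(u)$. For some data $\bar u$ of arbitrarily small total variation, and for all
$\tau$ in an interval $[0,\tau_0]$ with $\tau_0>0$, the solution $u(t)=S_t\bar u$ has a competitor $v$
which satisfies (\ref{beat}) together with $\eta(v)_t+q(v)_x\le0$.

For these data no weak solution satisfies the criterion at a.e.\ time, either in the
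class of all competitors or in the class of those obeying the entropy inequality.
\end{theorem}

The number $R(\bar u)$ is given explicitly by formula (\ref{Rform}) below. When $\eta$
is an entropy, it is the sum of the entropy productions in the Riemann problems at the
jumps of $\bar u$. By Theorem~\ref{t:1}, the trajectories of $S$ are
characterized among all weak solutions by the single scalar inequality
\[
H(u(T))~\le~H(u(0))+\int_0^TR(u(s))\,ds .
\]
This resembles De Giorgi's description of gradient flows \cite{AGS}. The estimate
(\ref{main}) has the right order: if a solution of Burgers' equation, with variation of
order $\sigma$, keeps one non-admissible jump of size $\sigma$ for a short time $t$, then both
sides are of order $\sigma^4t^2$.

Our starting point is the argument by which Bressan and De Lellis \cite{BDL}, extending
Bressan and Guerra \cite{BGu}, proved the uniqueness of Liu-admissible solutions.
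They cover the jump set by countably many Lipschitz curves, and consider only the times
which are Lebesgue points of the total variation between any two of these curves. At
such times the local comparison estimates of \cite{B95} hold with no further regularity
assumption, and can be inserted in the error formula \cite[Theorem 2.9]{Bbook}
\begin{equation}\label{err}
\bigl\|u(t)-S_tu(0)\bigr\|_{\L^1}~\le~L\int_0^t\liminf_{h\to0+}
\frac{\|u(\tau+h)-S_hu(\tau)\|_{\L^1}}{h}\,d\tau .
\end{equation}
This selection of times makes no use of admissibility. We apply it to an arbitrary weak
solution, and express both the integrand in (\ref{err}) and the excess
$\frac{d}{dt}H(u)-R(u)$ through sums over the jumps. The two sums are then compared by
means of a lemma on wave fans. When $\eta$ is an entropy, the minimality property in that
lemma goes back to Dafermos \cite{D89,D09}. We give a direct proof, which covers any
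uniformly convex $\eta$ and yields the quantitative bound needed for (\ref{main}).

\section{A lemma on wave fans}\label{s:2}

Fix a constant $\Lambda$, larger than twice the Lipschitz constant of $f$ near the origin.
A {\it wave fan} with end states $a,b$ is a BV function $\omega(\xi)$, equal to $a$ for
$\xi\le-\Lambda$ and to $b$ for $\xi\ge\Lambda$, such that $\omega(x/t)$ is a distributional solution for
$t>0$. The last condition means that
\begin{equation}\label{Fdef}
F(\xi)~\doteq~\xi\,\omega(\xi)-f(\omega(\xi))\qquad\hbox{is Lipschitz, with}\qquad F'=\omega .
\end{equation}
Increasing $\Lambda$ if necessary, we have the following facts from
\cite[Sections 13--15]{BiB} and \cite{Bi}.
\begin{itemize}
\item[{\bf (S1)}] For $\bar u\in\D$ and $-\infty\le\alpha<\beta\le+\infty$,
\[
\tv\bigl\{S_t\bar u\,;\ ]\alpha+\Lambda t,\,\beta-\Lambda t[\,\bigr\}~\le~
L\cdot\tv\bigl\{\bar u\,;\ ]\alpha,\beta[\,\bigr\}.
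\]
This follows from the localized form of (\ref{lip}), applied to $\bar u$ and its translates.
\item[{\bf (S2)}] The solution $S_t\bar u$ has a tangent fan $\bar\omega$ at every point $(0,y)$.
It depends only on $a=\bar u(y-)$ and $b=\bar u(y+)$, and will be called the {\it Liu fan}
with these end states.
\item[{\bf (S3)}] The Liu fan has total variation $\O(1)|b-a|$. It is locally constant
outside $n$ intervals of the form $|\xi-\lambda_i(a)|\le C|b-a|$. On the $i$-th interval, its
component along the $i$-th eigenvector of $Df(0)$ is monotone. Each of its jumps satisfies
the condition of Liu \cite{Liu}: the speed of the jump does not exceed the speed of the jump from
the same left state to any intermediate point of the Hugoniot curve.
\end{itemize}

\begin{lemma}\label{l:fan}
There exist $\delta,C>0$ such that the following holds. Let $\omega$ be a wave fan with
$|\omega|\le\delta$, and let $\bar\omega$ be the Liu fan with the same end states $a,b$. Then
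\begin{equation}\label{gap}
G(\omega)~\doteq~\int_{-\Lambda}^{\Lambda}\bigl[\eta(\omega)-\eta(\bar\omega)\bigr]\,d\xi~\ge~0,
\end{equation}
with equality only if $\omega=\bar\omega$. If $\omega$ consists of a single jump, then
\begin{equation}\label{quant}
\|\omega-\bar\omega\|_{\L^1}^2~\le~C\,|b-a|\,G(\omega).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} All constants below are independent of $\delta$, which is taken small.

\step{1} Choose coordinates in which $Df(0)$ is diagonal, and write $\lambda_i=\lambda_i(0)$.
Fix points
\[
-\Lambda=\xi_0<\lambda_1<\xi_1<\cdots<\lambda_n<\xi_n=\Lambda,\qquad\qquad J_i\doteq[\xi_{i-1},\xi_i].
\]
When working on $J_i$ we split $u=(s,w)$ and $f=(f^\parallel,f^\perp)$, the first entry being
the $i$-th coordinate. For $\xi\in J_i$ and small $s,Y$, the equation
$\xi w-f^\perp(s,w)=Y$ has a unique small solution $w=\phi(s,\xi,Y)$. Set
$g(s,\xi,Y)\doteq f^\parallel(s,\phi(s,\xi,Y))$. For $s,Y=\O(\delta)$, implicit differentiation gives
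\begin{equation}\label{small}
\begin{array}{c}
\phi,\ \phi_s,\ \phi_\xi,\ \phi_{s\xi},\ g_s-\lambda_i,\ g_{s\xi},\ g_Y~=~\O(\delta),\\[2mm]
\phi_Y~=~{\rm diag}\bigl((\xi-\lambda_j)^{-1}\bigr)_{j\ne i}+\O(\delta),\qquad\qquad
g_\xi+g_Y\phi~=~0 .
\end{array}
\end{equation}
Write $\omega=(s,w)$ and $F=(V,Y)$. By (\ref{Fdef}), a.e.\ on $J_i$ we have
\begin{equation}\label{red}
V=\xi s-g(s,\xi,Y),\qquad V'=s,\qquad Y'=w=\phi(s,\xi,Y).
\end{equation}
The same quantities for the Liu fan will carry a bar. By {\bf (S3)}, changing the sign of
the $i$-th coordinate if needed, we can assume that $\bar s$ is nondecreasing on $J_i$. We call
$s^-\le s^+$ its values at the endpoints.

\step{2} We claim that
\begin{equation}\label{P}
P(r,\xi)~\doteq~g\bigl(r,\xi,\bar Y(\xi)\bigr)-\xi r+\bar V(\xi)~\ge~0
\qquad\hbox{for all}~r\in[s^-,s^+],~\xi\in J_i .
\end{equation}
This is a form of the Liu condition, of the kind used for viscous profiles in \cite{MP}.
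By (\ref{small}) and (\ref{red}),
\begin{equation}\label{Pxi}
\partial_\xi P~=~\bar s-r+g_Y\cdot\bigl[\phi(\bar s,\xi,\bar Y)-\phi(r,\xi,\bar Y)\bigr]
~=~(\bar s-r)\bigl(1+\O(\delta)\bigr).
\end{equation}
Hence $P(r,\cdot)$ attains its minimum at a point $\xi^*$ where
$\bar s(\xi^*-)\le r\le\bar s(\xi^*+)$. If $r$ equals one of these two limits, then
$P(r,\xi^*)=0$.

Otherwise $\bar\omega$ has a jump at $\xi^*$. Let $u^\ell$ be its left state, and define $P^\ell$
as in (\ref{P}), with $\bar\omega$ replaced by the constant fan $u^\ell$. Then
$P^\ell(r,\xi^*)=P(r,\xi^*)$. The computation (\ref{Pxi}) shows that $P^\ell(r,\cdot)$ is decreasing.
This function vanishes at the speed of the jump from $u^\ell$ to the point of its $i$-th Hugoniot
curve having coordinate $r$. By the Liu condition, that speed is $\ge\xi^*$. Thus
$P^\ell(r,\xi^*)\ge0$, and (\ref{P}) follows.

\step{3} Let $Z\doteq F-\bar F$. This function vanishes at $\xi_0$ and $\xi_n$, and
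$Z'=\omega-\bar\omega$. On $J_i$ we write $Z=(z,Z^\perp)$, so that $z'=s-\bar s$. Let $\theta\ge0$
be the smallest number such that
\begin{equation}\label{theta}
|Z(\xi_k)|\le\theta\quad\hbox{for all}~k,\qquad\qquad
|Z^\perp|\le|z|+\theta\quad\hbox{on every}~J_i .
\end{equation}
From (\ref{small}) and (\ref{red}) we get $z=-P(s,\xi)+\O(\delta)\,(|z|+\theta)$. In view of
(\ref{P}), this implies
\[
s\notin[s^-,s^+]\qquad\hbox{a.e.\ on}\qquad\Omega_i\doteq\{\xi\in J_i\,;~z(\xi)>\theta\}.
\]
Therefore the function
\[
\gamma~\doteq~\begin{cases}(s-\bar s)^2&\hbox{on }J_i\setminus\Omega_i,\\[1mm]
(s-s^-)(s-s^+)+(s^+-\bar s)(\bar s-s^-)&\hbox{on }\Omega_i\end{cases}
\]
is nonnegative. Set $z_+\doteq\max\{z-\theta,0\}$, $z_-\doteq\max\{\theta-z,0\}$, and
\[
\Gamma_i~\doteq~\int_{J_i}\gamma\,d\xi+\int_{J_i}z_-\,d\bar s,\qquad\quad
\Gamma~\doteq~\sum_i\Gamma_i,\qquad\quad N_i~\doteq~\int_{J_i}|z|\,d\xi .
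\]
We shall bound $\theta$ and $N_i$ in terms of $\Gamma$, and then $\Gamma$ in terms of $G(\omega)$.

\step{4} Let $\psi(r,\xi)$ be a scalar function, of class $\C^2$ in $r$, such that
\begin{equation}\label{psi}
\psi_{rr}=\O(1),\qquad\psi_r=\O(\delta),\qquad
|\psi_r(r,\xi)-\psi_r(r,\xi')|\le C\delta\,|\xi-\xi'|
\end{equation}
for $r=\O(\delta)$ and $\xi,\xi'\in J_i$. Put
$\Delta\psi\doteq\psi(s(\xi),\xi)-\psi(\bar s(\xi),\xi)$. Outside $\Omega_i$ we use Taylor's formula
at $\bar s$. On $\Omega_i$ we use the linear interpolation of $\psi(\cdot,\xi)$ at the nodes
$s^\pm$, whose slope is
\[
\mu(\xi)~=~\int_0^1\psi_r\bigl(s^-+\sigma(s^+-s^-),\,\xi\bigr)\,d\sigma .
\]
Since $z'=0$ a.e.\ on the set $\{z=\theta\}$, the result is
\begin{equation}\label{taylor}
\Delta\psi~=~\mu\,z_+'-\psi_r(\bar s,\xi)\,z_-'+\tfrac12\,\kappa\,\gamma\qquad\hbox{a.e.\ on }J_i,
\end{equation}
where $\kappa(\xi)$ lies between the infimum and the supremum of $\psi_{rr}$.

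We integrate the first two terms by parts. By (\ref{psi}), both $\mu$ and $\mu'$ are
$\O(\delta)$. The derivative of the function $\xi\mapsto\psi_r(\bar s(\xi),\xi)$ is a measure
$\tilde\kappa\,d\bar s+\O(\delta)\,d\xi$, where $\tilde\kappa$ obeys the same bounds as $\kappa$.
For every $[\alpha,\beta]\subseteq J_i$ this yields
\begin{equation}\label{upper}
\left|\int_\alpha^\beta\Delta\psi\,d\xi\right|+\left|\int_\alpha^\beta\sgn(z-\theta)\,\Delta\psi\,d\xi\right|
~\le~C\Gamma_i+C\delta\bigl(|z(\alpha)|+|z(\beta)|+\theta+N_i\bigr).
\end{equation}
Indeed, the factor $\sgn(z-\theta)$ only changes the sign of the second term in (\ref{taylor}),
and does not increase the absolute value of the third. If in addition $\psi_{rr}\ge c>0$, the same
computation gives
\begin{equation}\label{lower}
\int_{J_i}\Delta\psi\,d\xi~\ge~\frac c2\,\Gamma_i-C\delta\,(\theta+N_i).
\end{equation}
Since $\bar Y'=\O(\delta)$, the bounds (\ref{small}) show that each of the three choices of
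$\psi$ made below satisfies (\ref{psi}).

\step{5} First take $\psi=g(r,\xi,\bar Y(\xi))-\lambda_ir$. By (\ref{red}),
\[
z-(\xi-\lambda_i)\,z'~=~-\Delta\psi+\O(\delta)\,(|z|+\theta).
\]
Multiply by $\sgn(z-\theta)$ and integrate over $J_i$. After an integration by parts, the left
hand side becomes $2\int_{J_i}|z-\theta|\,d\xi+\O(\theta)$. Using (\ref{upper}) and absorbing
the terms $\O(\delta)N_i$, we find
\begin{equation}\label{N}
N_i~\le~C(\Gamma_i+\theta).
\end{equation}

Next, for $j\ne i$ take $\psi=\phi_j(r,\xi,\bar Y(\xi))/(\xi-\lambda_j)$. By (\ref{small}) and
(\ref{red}), the $j$-th component of $Z$ satisfies
\[
\left(\frac{Z_j}{\xi-\lambda_j}\right)'~=~\Delta\psi+\O(\delta)\,(|z|+\theta)\qquad\hbox{on }J_i .
\]
We integrate this equation from $\xi_0$ to the right across the intervals $J_i$ with $i<j$,
and from $\xi_n$ to the left across those with $i>j$. By (\ref{theta}), (\ref{upper}) and (\ref{N}),
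\begin{equation}\label{Zj}
|Z_j(\xi)|~\le~C\Gamma+C\delta\bigl(|z(\xi)|+\theta\bigr)\qquad\hbox{for}~\xi\in J_i,~~i\ne j .
\end{equation}
For $0<k<n$, the point $\xi_k$ belongs to both $J_k$ and $J_{k+1}$, so (\ref{Zj}) bounds every
component of $Z(\xi_k)$. Since $\theta$ is the smallest number satisfying (\ref{theta}), we
obtain $\theta\le C\Gamma+C\delta\theta$. Hence
\begin{equation}\label{all}
\theta+\sum_iN_i+\|Z\|_{\L^1}~\le~C\Gamma .
\end{equation}

\step{6} Finally take $\psi=\eta\bigl(r,\phi(r,\xi,\bar Y(\xi))\bigr)$. Since
$\nabla\eta=\O(\delta)$ and $\phi_s=\O(\delta)$, we have $\psi_{rr}\ge c>0$ and
\[
\eta(\omega)-\eta(\bar\omega)~=~\Delta\psi+\O(\delta)\,|Z^\perp|\qquad\hbox{on }J_i .
\]
From (\ref{lower}) and (\ref{all}) it follows that
\begin{equation}\label{GG}
G(\omega)~\ge~\frac c2\,\Gamma-C\delta\,\Gamma~\ge~\frac c4\,\Gamma .
\end{equation}
This proves (\ref{gap}). If $G(\omega)=0$, then $Z\equiv0$ by (\ref{all}), and so $\omega=\bar\omega$.

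\step{7} Assume now that $\omega$ is a single jump. Its speed lies within $C|b-a|$ of one of
the numbers $\lambda_i(a)$. Both fans are constant near each $\xi_k$, and
$|\omega-\bar\omega|\le C|Z|\le C\theta$ at these points, because $\xi_k$ is not an eigenvalue of $Df(0)$.
Consequently, on each $J_i$ there is a point $\xi^*$, possibly an endpoint, such that
$s=s^-+\O(\theta)$ to its left and $s=s^++\O(\theta)$ to its right. Thus $z'\le C\theta$ on the
left and $z'\ge-C\theta$ on the right. The function $z_+\ge 0$ inherits these bounds and vanishes at
both ends of $J_i$. Hence
\[
\int_{\Omega_i}|z'|\,d\xi~=~\int_{J_i}|z_+'|\,d\xi~\le~C\theta .
\]
On the part of $J_i$ where $|\xi-\lambda_i(a)|>C|b-a|$, both fans keep their values at the
endpoints, so $|z'|\le C\theta$. On the rest of $J_i\setminus\Omega_i$ we have $(z')^2=\gamma$,
and we use the Cauchy--Schwarz inequality. Since $|\omega-\bar\omega|\le C(|z'|+|Z^\perp|)$,
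by (\ref{all}) and (\ref{GG}) we conclude
\[
\|\omega-\bar\omega\|_{\L^1}~\le~C\sqrt{|b-a|\,G(\omega)}+C\,G(\omega).
\]
As $G(\omega)\le C\|\omega-\bar\omega\|_{\L^\infty}\le C|b-a|$, this yields (\ref{quant}).
\hfill$\square$

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}\label{s:3}

We take $M$ so small that all functions in $\D$ are bounded by the constant $\delta$ of
Lemma~\ref{l:fan}, and that $\eta$ is convex on the ball of radius $M$. Every weak solution is Lipschitz
continuous from its time interval into $\L^1$ \cite[Theorem 4.3.1]{Dbook}, and the rescalings in {\bf (A3)}
have the same Lipschitz constant. Therefore, when they converge, they converge in
$\L^1_{loc}(\R)$ for each fixed $t\ge0$. The limit is then a wave fan with end states
$v(\tau,y\pm)$.

\step{1} We call a weak solution $v$ {\it regular} at time $\tau$ if it has the following
two properties.
\begin{itemize}
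\item[{\bf (R1)}] It has a tangent fan at every point $(\tau,y)$. This fan is constant if
$v(\tau)$ is continuous at $y$.
\item[{\bf (R2)}] For every $\ve>0$ there is a finite set $X\subset\R$ such that, for each component
$I=\,]\alpha,\beta[$ of $\R\setminus X$, one has $\tv\{v(\tau);I\}\le\ve$ and
\[
\lim_{h\to0+}\frac1h\int_0^h\max\bigl\{m_I(t)-\ve,\,0\bigr\}\,dt~=~0 .
\]
Here $m_I(t)\doteq\tv\{v(\tau+t);I_t\}$ and $I_t\doteq\,]\alpha+\Lambda t,\,\beta-\Lambda t[\,$.
\end{itemize}
The conditions on $X$ remain true if more points are added to it. By {\bf (S1)} and
{\bf (S2)}, the trajectories of $S$ are regular at all times.

\step{2} We claim that every weak solution $u$ is regular at a.e.\ time $\tau$, and that its
tangent fans at such a time are constants or single jumps.

We use the following result, proved in \cite[Section 1, and Steps 1--2 of Section 2]{BDL}
from {\bf (A1)} alone. There exist a null set of times and countably many functions $x=\chi_j(t)$,
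with Lipschitz constant $\le\Lambda$, such that for $\tau$ outside this null set each point $(\tau,y)$ is
of one of two types. Either $u$ is approximately continuous at $(\tau,y)$, and
$u(\tau,\cdot)$ is continuous at $y$. Or else $(\tau,y)$ is a point of approximate jump satisfying the
Rankine--Hugoniot equations, and $y=\chi_j(\tau)$ for some $j$. This gives {\bf (R1)}, with
fans of the required form.

To obtain {\bf (R2)} we argue as in \cite{BDL}. Add to the family $\{\chi_j\}$ all rational constants, and
also $\pm\infty$. The functions
\[
W_{jk}(t)~\doteq~\tv\bigl\{u(t)\,;\ ]\chi_j(t),\chi_k(t)[\,\bigr\},
\]
set equal to zero when the interval is empty, are bounded and lower semicontinuous. Hence a.e.\ $\tau$
is a Lebesgue point for all of them. For such a $\tau$, choose a finite set $X$, made of jump points
of $u(\tau)$ and of rational numbers, so that $u(\tau)$ has variation $\le\ve$ on each component $I$ of
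$\R\setminus X$. Then $I=\,]\chi_j(\tau),\chi_k(\tau)[$ for some $j,k$. The Lipschitz bound on
these curves implies $m_I(t)\le W_{jk}(\tau+t)$, while $W_{jk}(\tau)\le\ve$. This proves the claim.

\step{3} Let $v$ be regular at $\tau=0$, with $v(0)=\bar u$, and let $\ve,X$ be as in {\bf (R2)}.
In each component $I$ choose a point $x_I$, and put $A_I=Df(\bar u(x_I))$. As in \cite{B95},
on the trapezoid with sections $I_t$ we compare $v$ with the solution of
\[
v^\flat_t+A_Iv^\flat_x~=~0,\qquad\qquad v^\flat(0)=\bar u .
\]
The difference $v-v^\flat$ solves the same linear system, with zero data and with source
$-(f(v)-A_Iv)_x$. At time $t$, this source is a measure whose mass on $I_t$ is at most
\[
C\,m_I(t)\cdot\sup_{I_t}|v(t)-\bar u(x_I)|~\le~C\,m_I(t)\bigl(m_I(t)+\ve+o(1)\bigr)
\qquad\hbox{as }t\to0 .
\]
Here we used that $v(t)\to\bar u$ in $\L^1$. Observe that $\sum_Im_I\le M$ and
$m_I^2\le\ve\,m_I+M\max\{m_I-\ve,0\}$. Integrating along the characteristics of the linear system,
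from {\bf (R2)} we get
\begin{equation}\label{flat}
\sum_I\int_{I_h}|v(h)-v^\flat(h)|\,dx~\le~C\ve h+o(h).
\end{equation}
On $I_h$, the function $v^\flat(h)-\bar u$ is bounded by $C\ve$ and has $\L^1$ norm
$\le Ch\cdot\tv\{\bar u;I\}$. Hence we also have
\begin{equation}\label{L2}
\sum_I\int_{I_h}|v(h)-\bar u|^2\,dx~\le~C\ve h+o(h).
\end{equation}

\step{4} We now compute the rate of change of $H$. For a wave fan with end states $a,b$, define
\[
E(\omega)~\doteq~\int_{-\Lambda}^\Lambda\eta(\omega)\,d\xi-\Lambda\bigl(\eta(a)+\eta(b)\bigr)
+\nabla\eta(b)\cdot f(b)-\nabla\eta(a)\cdot f(a).
\]
Given $\bar u\in\D$, call ${\cal J}$ its set of jump points. Let $\nu$ be the nonatomic part of the measure
$\frac{d}{dx}\nabla\eta(\bar u)$. Let $v$ be a weak solution with $v(0)=\bar u$, which has a tangent fan
$\omega_y$ at each $y\in{\cal J}$. We claim that
\begin{equation}\label{rate}
\liminf_{h\to0+}\frac{H(v(h))-H(\bar u)}{h}~\ge~\int f(\bar u)\cdot d\nu+\sum_{y\in{\cal J}}E(\omega_y).
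\end{equation}
Moreover, if $v$ is regular at time $0$, we claim that the limit exists and equality holds. The series converges absolutely,
because $|E(\omega)|\le C\tv\{\omega\}$ and $\sum_y\tv\{\omega_y\}\le M$ by lower semicontinuity.

Write $\eta(u|u')\doteq\eta(u)-\eta(u')-\nabla\eta(u')\cdot(u-u')\ge0$, and consider the averaged flux
\[
K_h(x)~\doteq~\frac1h\int_0^hf(v(t,x))\,dt .
\]
By the conservation law, $K_h$ has a Lipschitz representative, with $hK_h'=\bar u-v(h)$. An integration
by parts gives
\begin{equation}\label{split}
\frac{H(v(h))-H(\bar u)}{h}~=~\frac1h\int\eta\bigl(v(h)\,|\,\bar u\bigr)\,dx+\int K_h\cdot d\nu
+\sum_{y\in{\cal J}}K_h(y)\cdot\bigl[\nabla\eta(\bar u(y+))-\nabla\eta(\bar u(y-))\bigr].
\end{equation}

The functions $K_h-f(\bar u)$ are uniformly bounded in BV and tend to zero in $\L^1$. By Helly's theorem,
every sequence $h\to0$ has a subsequence along which they tend to zero outside a countable set.
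Since $\nu$ has no atoms, the second term in (\ref{split}) converges to $\int f(\bar u)\cdot d\nu$.

Next, fix $y\in{\cal J}$ and put $a=\bar u(y-)$, $b=\bar u(y+)$. The functions $\xi\mapsto K_h(y+h\xi)$ are
uniformly Lipschitz. They converge in $\L^1_{loc}$, hence locally uniformly, to the averaged flux of
the solution $\omega_y(x/t)$ over $0<t<1$. Therefore $K_h(y)\to k_y$, where by conservation
\[
k_y~=~f(a)-\int_{-\Lambda}^0(\omega_y-a)\,d\xi~=~f(b)+\int_0^\Lambda(\omega_y-b)\,d\xi .
\]
By dominated convergence we can pass to the limit in the last sum in (\ref{split}). In addition,
\[
\frac1h\int_{y-\Lambda h}^{y+\Lambda h}\eta\bigl(v(h)\,|\,\bar u\bigr)\,dx~\longrightarrow~
e_y~\doteq~\int_{-\Lambda}^0\eta(\omega_y|a)\,d\xi+\int_0^\Lambda\eta(\omega_y|b)\,d\xi .
\]
The two expressions for $k_y$ show that
\[
e_y+k_y\cdot\bigl[\nabla\eta(b)-\nabla\eta(a)\bigr]~=~E(\omega_y).
\]
Since $\eta(\cdot|\cdot)\ge0$, the lower limit of the first term in (\ref{split}) is at least
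$\sum_ye_y$. This proves (\ref{rate}). If $v$ is regular, then by {\bf (R1)} and (\ref{L2}) the
upper limit of the same term is at most $\sum_ye_y+C\ve$, for every $\ve>0$. This proves the second claim.

\step{5} Applying Step 4 to $v(t)=S_t\bar u$, we see that the limit (\ref{Rdef}) exists, and that
\begin{equation}\label{Rform}
R(\bar u)~=~\int f(\bar u)\cdot d\nu+\sum_{y\in{\cal J}}E(\bar\omega_y),
\end{equation}
where $\bar\omega_y$ are the Liu fans at the jumps of $\bar u$. Being a pointwise limit of continuous
functions, $R$ is a Borel function on $\D$. It is bounded, by (\ref{lip}). If $\eta$ is an
entropy with flux $q$, the chain rule for $\nabla\eta\cdot f-q$ turns (\ref{Rform}) into
\[
R(\bar u)~=~\sum_{y\in{\cal J}}\left\{\int_{-\Lambda}^\Lambda\eta(\bar\omega_y)\,d\xi
-\Lambda\bigl(\eta(\bar u(y-))+\eta(\bar u(y+))\bigr)+q(\bar u(y+))-q(\bar u(y-))\right\}.
\]

Now let $u$ be any weak solution, and let $\tau$ be one of the times found in Step 2. Call $\omega_y$ the
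tangent fans of $u$ at the jumps of $u(\tau)$. Since $E(\omega_y)-E(\bar\omega_y)=G(\omega_y)$,
Step 4 and Lemma~\ref{l:fan} give
\begin{equation}\label{excess}
{\cal G}(\tau)~\doteq~\frac{d^+}{dt}H(u(t))\Big|_{t=\tau}-R(u(\tau))~=~\sum_yG(\omega_y)~\ge~0 .
\end{equation}
Given $\ve>0$, choose one set $X$ for which {\bf (R2)} holds both for $u$ and for the trajectory
$S_{t-\tau}u(\tau)$. On the intervals $I_h$, apply (\ref{flat}) to both solutions, with the same
function $v^\flat$. On the intervals $[y-\Lambda h,\,y+\Lambda h]$, $y\in X$, use {\bf (R1)}. Letting first
$h\to0$ and then $\ve\to0$, we obtain
\[
\limsup_{h\to0+}\frac{\|u(\tau+h)-S_hu(\tau)\|_{\L^1}}{h}~\le~\sum_y\|\omega_y-\bar\omega_y\|_{\L^1}\,.
\]
Each $\omega_y$ is a single jump. By (\ref{quant}), the right hand side is therefore at most
\[
C\sum_y\sqrt{|u(\tau,y+)-u(\tau,y-)|\;G(\omega_y)}~\le~C\sqrt{\tv\{u(\tau)\}\cdot{\cal G}(\tau)}\,.
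\]
We insert this bound in (\ref{err}) and use the Cauchy--Schwarz inequality. Since $t\mapsto H(u(t))$ is
Lipschitz continuous, $\int_0^t{\cal G}\,d\tau$ equals the last factor in (\ref{main}). This proves Theorem~\ref{t:1}.

\step{6} Under the assumption of Theorem~\ref{t:2}(i), for a.e.\ $\tau$ the competitor
$v(t)=S_{t-\tau}u(\tau)$ does not satisfy (\ref{beat}). This means that ${\cal G}(\tau)\le0$. By
(\ref{excess}) we have ${\cal G}=0$ a.e., and (\ref{main}) yields $u(t)=S_tu(0)$.

To prove (ii), let $v$ be a tangential competitor, with fans $\omega_y$. By (\ref{rate}),
(\ref{Rform}) and (\ref{gap}),
\[
\liminf_{h\to0+}\frac{H(v(\tau+h))-H(u(\tau))}{h}~\ge~R(u(\tau))+\sum_yG(\omega_y)~\ge~R(u(\tau)).
\]
The last number is the right derivative of $H$ along the trajectory $u$. \hfill$\square$

\section{Proof of Theorem \ref{t:3}}\label{s:4}

The competitor will replace a stationary shock by an expanding layer where the entropy is low. Left to itself,
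this layer would shrink. It is kept open by thin, fast pulses, which cross it at a geometric
sequence of times.

\step{1} Choose $f_0\in\C^\infty_c(\,]-3,3[\,)$, with $f_0>0$ on $]-1,1[\,$, such that $f_0$ and
$\Phi(u)\doteq\int_0^uf_0$ take the values
\[
\begin{array}{c|ccccc}
u&-2&-1&0&1&2\\ \hline
f_0(u)&-35&0&1&0&-35\\
\Phi(u)&34&-54&0&1&-106
\end{array}
\]
These requirements are compatible, since $\Phi(-1)<\Phi(0)<\Phi(1)$. The stationary jump $u=\sgn x$
satisfies Oleinik's condition for the flux $f_0$. Hence it is the vanishing viscosity solution with these data.

A jump from $a$ to $b$, moving with the Rankine--Hugoniot speed, dissipates the entropy
$u^2/2$ at the rate
\[
d(a,b)~=~\Phi(b)-\Phi(a)-\tfrac12(b-a)\bigl(f_0(a)+f_0(b)\bigr).
\]
From the table we compute
\begin{equation}\label{diss}
\begin{array}{c}
d(2,-2)=d(-2,0)=d(0,-2)=0,\qquad d(-1,2)=d(0,1)=\frac12,\\[2mm]
d(2,0)=72,\qquad d(-1,0)=\frac{107}2,\qquad d(-2,1)=\frac{39}2 .
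\end{array}
\end{equation}

\step{2} For $1\le t\le\frac98$, define
\[
U(t,x)~\doteq~\max\Big\{\,|x|,~~2-t,~~\min\bigl\{\tfrac94-t,~\,1+35(t-1)-2|x+1|\bigr\}\Big\}.
\]
Each affine piece of $U$ satisfies $U_t+f_0(U_x)=0$. One checks directly that
\[
U(1,x)=\max\{|x|,1\},\qquad\qquad U(\tfrac98,x)=\max\{|x|,\tfrac98\}.
\]
Therefore the rule $U(\frac98t,\frac98x)=\frac98U(t,x)$ extends $U$ to a Lipschitz function for all $t>0$.
It satisfies $U(0+,x)=|x|$, and $U(t,x)=|x|$ for $|x|\ge2t$. Consequently $v_0\doteq U_x$ solves
$v_t+f_0(v)_x=0$ in distributions, with initial data $\sgn x$.

For $1<t<\frac98$, the values taken by $v_0(t,\cdot)$, from left to right, are
\[
\begin{array}{ll}
-1,\ 2,\ -2,\ 0,\ 1&\qquad\hbox{if}\quad0<t-1<\frac1{144},\\[1mm]
-1,\ 2,\ 0,\ -2,\ 0,\ 1&\qquad\hbox{if}\quad\frac1{144}<t-1<\frac3{152},\\[1mm]
-1,\ 0,\ -2,\ 0,\ 1&\qquad\hbox{if}\quad\frac3{152}<t-1<\frac2{19},\\[1mm]
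-1,\ 0,\ -2,\ 1&\qquad\hbox{if}\quad\frac2{19}<t-1<\frac18 .
\end{array}
\]
Hence $\tv\{v_0(t)\}\le10$ at all times. Every jump of $v_0$ appears in the list (\ref{diss}), so $v_0$ satisfies
the entropy inequality.

\step{3} Let $1\le t\le\frac98$. The set where $U>|x|$ contains the interval $|x|<2-t$, and so has
length at least $\frac74$. Almost everywhere on this set, $v_0\in\{0,\pm2\}$. Outside it, $v_0=\sgn x$. Where $|v_0|=2$ we have
$2-t\le U\le\frac94-t$, so each of the two pieces with slope $\pm2$ has length at most $\frac18$. Thus
\[
\int\frac{v_0^2(t,x)-1}{2}\,dx~\le~\frac12\Bigl(-\frac74+4\cdot\frac14\Bigr)~=~-\frac38~\le~-\frac t3\,.
\]
By scaling, for all $t>0$ we have
\begin{equation}\label{gain}
\int\frac{v_0^2(t,x)-1}{2}\,dx~\le~-\frac t3\,,\qquad\qquad\int\bigl(v_0(t,x)-\sgn x\bigr)\,dx~=~0 .
\end{equation}

\step{4} To obtain arbitrarily small data for one fixed flux, put $\ve_k=8^{-k}$ and
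\[
f(u)~\doteq~\sum_{k\ge1}\ve_k^{\,k}\,f_0\Bigl(\frac u{\ve_k}-4\Bigr).
\]
The terms are supported in the disjoint intervals $]\ve_k,7\ve_k[\,$, and $f\in\C^\infty(\R)$. Fix a large
$k$. Let $\bar u=\ve_k(4+\sgn x)$ for $|x|<1$, and $\bar u=0$ elsewhere. By finite propagation speed,
there is $\tau_0>0$ such that $S_t\bar u=\bar u$ for $|x|<\frac12$ and $t\le2\tau_0$.

Given $\tau\in[0,\tau_0]$, for small $h\ge0$ define
\[
v(\tau+h,x)~\doteq~\begin{cases}\ve_k\bigl(4+v_0(\ve_k^{\,k-1}h,\,x)\bigr)&\hbox{if }|x|<\frac12,\\[1mm]
(S_{\tau+h}\bar u)(x)&\hbox{otherwise.}\end{cases}
\]
This function has total variation $\O(\ve_k)$, so it takes values in $\D$ when $k$ is large. It is a weak
solution, and it satisfies the entropy inequality, because an affine change of the unknown preserves
the quadratic entropy up to a positive factor and affine terms. By (\ref{gain}),
\[
H(v(\tau+h))-H(S_{\tau+h}\bar u)~\le~-\tfrac13\,\ve_k^{\,k+1}\,h .
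\]
Since $H(S_t\bar u)$ has a right derivative at $t=\tau$, this implies (\ref{beat}).

Finally, both classes in the statement contain the trajectories of $S$. By Theorem~\ref{t:2}(i),
a weak solution with data $\bar u$ satisfying the criterion at a.e.\ time would coincide with $S_t\bar u$.
We have just seen that this solution violates the criterion at every $\tau\in[0,\tau_0]$.
\hfill$\square$

\end{document}
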